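\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\At}{\mathrm{At}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ev}{ev}

\begin{document}
\title{Integrality of $L^2$-Betti numbers\\ for groups acting on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the strong Atiyah conjecture over $\C$ for the groups with finite
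subgroups of bounded order in a class $\cE$ which contains all locally
indicable and all elementary amenable groups and is closed under graphs of
groups with arbitrary edge groups. Examples are Higman's group, the simple
groups of Burger and Mozes, and all subgroups of $SL_2(\Q)$. The conjecture
also passes through extensions with quotient in $\cE$, and from arbitrary
vertex stabilizers to a group acting on a locally finite tree.
\end{abstract}

\section{Introduction}

Atiyah \cite{At} defined $L^2$-Betti numbers and asked which values they take.
The expected answer is a statement about matrices over group rings. Throughout,
$K$ is a subfield of $\C$ which is closed under complex conjugation.

\begin{definition}
Let $m\ge1$. A group $G$ \emph{satisfies $\At(m)$} if, for every matrix $X$
over $KG$, the kernel of $X\colon l^2(G)^n\to l^2(G)^r$ has von Neumann
dimension in $\frac1m\Z$. If the orders of the finite subgroups of $G$ are
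bounded, the \emph{strong Atiyah conjecture} asserts $\At(m)$ for their least
common multiple $m$.
\end{definition}

The property $\At(m)$ passes to subgroups. It implies that the $L^2$-Betti
numbers of finite complexes with fundamental group $G$ lie in $\frac1m\Z$.
The bound on the finite subgroups cannot be omitted \cite{GLSZ}.

Linnell \cite{Li} proved the conjecture for his class $\mathcal C$, which is
built from free groups and elementary amenable extensions. Schick \cite{Sc}
proved it over $\Q$ for a class $\mathcal D$ of torsion-free groups which is
also closed under direct and inverse limits, and Jaikin-Zapirain \cite{Ja}
extended this to $\C$. It is further known for locally indicable groups
\cite{JL}, for braid groups \cite{LS1,Ja} and for virtually compact special
groups \cite{Sv,Ja}. See \cite{FN} for other cases and for the present state of
the problem.

The closest earlier work is by S\'anchez-Peralta \cite{SP}, who showed that the
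conjecture passes to graphs of groups with \emph{finite} edge groups. He also
considered the class $\mathcal T$ generated from finite groups by directed
unions and arbitrary graphs of groups. He proposed that it should satisfy the
conjecture, and proved this when all the graphs of groups involved are
virtually locally indicable. An early preprint on graphs of groups is
\cite{pre}. Group rings of graphs of groups are embedded in skew fields in
\cite{FS}; see also \cite{FGS}. Such an embedding does not by itself determine
von Neumann dimensions.

All our actions on trees are without inversions.

\begin{definition}\label{defE}
Let $\cE$ be the smallest class of groups with the following properties.
\begin{enumerate}
\item It contains all locally indicable and all elementary amenable groups.
\item\label{ext} If $p\colon G\to Q$ is a homomorphism, $Q\in\cE$, and
$p^{-1}(E)\in\cE$ for all finite $E\le Q$, then $G\in\cE$.
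\item\label{uni} It is closed under directed unions.
\item\label{tre} If $G$ acts on a tree with all vertex stabilizers in $\cE$,
then $G\in\cE$.
\end{enumerate}
\end{definition}

We write $\cR G$ for the $*$-regular closure of $KG$ in the algebra $\cU G$ of
operators affiliated to the group von Neumann algebra $\cN G$.

\begin{theorem}\label{main}
Let $Q\in\cE$ and let $p\colon G\to Q$ be a homomorphism such that $p^{-1}(E)$
satisfies $\At(m)$ for every finite $E\le Q$. Then $G$ satisfies $\At(m)$.
Moreover, $K_0(\cR G)$ is generated by the images of the groups
$K_0(\cR p^{-1}(E))$.
\end{theorem}

For elementary amenable $Q$ and torsion-free $G$, the first assertion is
\cite[Proposition 3.1]{Sc}, the extension step in the construction of
$\mathcal D$. Thus the conjecture now holds for every torsion-free group which
maps to some $Q\in\cE$ with the preimages of finite subgroups in $\mathcal D$.

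\begin{corollary}\label{cor}
Every $G\in\cE$ with finite subgroups of bounded order satisfies the strong
Atiyah conjecture over $\C$. It also satisfies the algebraic Atiyah conjecture:
$K_0(\cR G)$ is generated by the images of $K_0(KE)$ for finite $E\le G$.
If $G$ is torsion-free, then $\cR G$ is a skew field.
\end{corollary}

This settles both conjectures for the class $\mathcal T\subset\cE$. For a single
splitting we can allow more general vertex groups.

\begin{theorem}\label{trees}
Let $G$ act on a tree, and let all vertex stabilizers satisfy $\At(m)$. Suppose
that for each vertex $v$ and each edge $e$ at $v$ one of the following holds.
\begin{enumerate}
\item $G_e$ contains a normal subgroup $N$ of $G_v$ such that $G_v/N$ has a
subgroup of finite index in $\cE$.
\item $G_e$ is finite and $K=\C$.
\end{enumerate}
Then $G$ satisfies $\At(m)$. In particular, this holds for arbitrary edge groups
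if the vertex groups are virtually locally indicable, and for arbitrary vertex
groups satisfying $\At(m)$ if the tree is locally finite.
\end{theorem}

The second alternative is the case treated in \cite{SP}.

\begin{proposition}\label{class}
The class $\cE$ contains $\mathcal C$. It is closed under subgroups, direct
sums, free products, and extensions with torsion-free quotient. It contains
every group which acts on a finite product of trees, preserving the factors,
with vertex stabilizers in $\cE$.
\end{proposition}

\begin{example}
The following groups satisfy the strong Atiyah conjecture over $\C$.
\begin{enumerate}
\item Higman's group \cite{Hi}, an iterated amalgam of four copies of $BS(1,2)$.
\item Lattices in finite products of locally finite trees which preserve the
factors and have finite subgroups of bounded order. These include the finitely
presented torsion-free simple groups of Burger and Mozes \cite{BM}.
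\item All subgroups of $SL_2(\Q)$. Indeed, $SL_2(\Z[1/n])$ acts on a product of
Bruhat--Tits trees with virtually free stabilizers.
\item Amalgams and HNN extensions, along arbitrary subgroups, of locally
indicable groups, braid groups and torsion-free virtually compact special
groups.
\end{enumerate}
The groups of Higman and of Burger--Mozes are finitely presented and have no
non-trivial finite quotient. So they are not virtually locally indicable. By
induction over the definitions, they map trivially to every group in
$\mathcal C$ or $\mathcal D$.
\end{example}

\subsection*{Organization of the paper}

Section \ref{sec:rat} describes $\cR G$ and a lifting property of it. In Section
\ref{sec:stable} we replace an arbitrary Hilbert module by a flag of modules
defined over the group ring. This is an instance of the Harder--Narasimhan
filtration \cite{HN}. In Section \ref{sec:tree} we express the dimension of a
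kernel as a maximum over Hilbert modules for the edge groups, and use the flags
to find a maximizer defined over their group rings. The cutting argument there
descends from the Fredholm module of \cite{JV,Li}, and the maximum formula is
akin to the description of atoms of free convolutions in \cite{BBL}. Section
\ref{sec:ext} treats extensions, Section \ref{sec:proofs} proves the results
above, and Section \ref{sec:gen} states what remains open.

\section{Rational submodules}\label{sec:rat}

Matrices act on columns from the left. A \emph{submodule} of $l^2(G)^n$ is a
closed subspace invariant under right translation; sums and images of submodules
are understood to be closed. Through their projections, submodules correspond to
finitely generated right submodules of $(\cU G)^n$. This correspondence respects
sums, intersections, kernels and images. The dimension is faithful and additive,
and $\cU G$ is von Neumann regular. See \cite[Chapters 1 and 8]{Lu}.

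For $H\le G$ and a submodule $W\subset l^2(H)^n$, let
$W^G=\bigoplus_{Hg}Wg\subset l^2(G)^n$. It has the same projection and the same
dimension as $W$, and $W\mapsto W^G$ commutes with the operations above.

Every matrix $X$ over a regular ring $S$ has a companion $X^-$ with $XX^-X=X$.
Hence a linear system over $S$ which is solvable in a larger ring is solvable
in $S$, and a row which annihilates $\ker X\subset S^n$ has the form $YX$.

\begin{definition}
A submodule is \emph{rational} if it is $\pi(\ker X)$ for a matrix $X$ over $KG$
and a coordinate projection $\pi$. Let $\cR G$ be the set of $x\in\cU G$ whose
graph is rational. We say that $X$ \emph{defines} $x$ if this graph is the
projection of $\ker X$ to the first two coordinates.
\end{definition}

The next lemma is essentially known \cite{LS2,Ja}. It shows that this
description of $\cR G$ agrees with the one in the introduction.

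\begin{lemma}\label{basic}
\begin{enumerate}
\item Rational submodules are closed under finite sums, direct sums and
intersections, under orthogonal complements, and under images and preimages by
matrices over $KG$.
\item $\cR G$ is the smallest regular subring of $\cU G$ containing $KG$, and it
is $*$-closed. A submodule is rational if and only if its projection has entries
in $\cR G$.
\item\label{kzero} $K_0(\cR G)$ is generated by the classes of kernels of
matrices over $KG$. So $\At(m)$ holds if and only if all classes in $K_0(\cR G)$
have dimension in $\frac1m\Z$. In that case $\cR G$ is semisimple.
\item\label{epic} Ring homomorphisms on $\cR G$ which agree on $KG$ are equal.
\end{enumerate}
\end{lemma}
\begin{proof}
We work with $\cU G$-modules.

1. We have $y\perp\pi(\ker X)$ if and only if $\pi^*y\in\im X^*$. The other
claims follow by introducing auxiliary unknowns.

2. By 1, $\cR G$ is a $*$-subring, and matrices over it have rational graphs and
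images. The projection onto $V$ sends $u$ to $w$ if and only if $w\in V$ and
$u-w\in V^\perp$; so its graph is rational if $V$ is. The relative inverse of
$x$ sends $u$ to $w$ if and only if $w\perp\ker x$ and $xw-u\perp\im x$. Thus
$\cR G$ is regular. If $X$ defines $x$, then $X\xi=0$, $\xi_1=1$ is solvable in
any regular subring containing $KG$, and this forces $\xi_2=x$.

3. The class of $\pi(\ker X)$ is $[\ker X]-[\ker X\cap\ker\pi]$. Under $\At(m)$
there is no infinite orthogonal family of non-zero idempotents, so the regular
ring $\cR G$ is semisimple.

4. Let $X$ define $x$. Over $\cR G$ there are a solution $\xi=(1,x,\dots)$ and a
row $Y$ with $\pr_2-x\pr_1=YX$. If $\rho,\rho'$ agree on $KG$, then
$\rho'(x)-\rho(x)=\rho(Y)\rho'(X)\rho'(\xi)=0$.
\end{proof}

\begin{definition}
A \emph{lift} for $G$ consists of a ring $B$ with an ideal $J$ such that $J^2=0$
and $B/J=\cR G$, and a ring homomorphism $\rho\colon KG\to B$ which reduces to
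the inclusion. It \emph{extends over} $H\le G$ if $\rho|_{KH}$ extends to a ring
homomorphism $\cR H\to B$. We call $G$ \emph{rigid over} $N\le G$ if every lift
which extends over $N$ extends over $G$.
\end{definition}

By Lemma \ref{basic}(\ref{epic}), an extension is unique and reduces to the
inclusion. We denote it by $\rho$ again. Rigidity is transitive, and a group
which is rigid over $N$ is rigid over every larger subgroup.

\begin{lemma}\label{crit}
Let $\rho$ be a lift. Suppose that for every matrix $X$ over $KG$, every solution
of $X\xi=0$ over $\cR G$ is the reduction of a solution of $\rho(X)\hat\xi=0$
over $B$. Then $\rho$ extends over $G$.
\end{lemma}
\begin{proof}
Let $S$ be the set of $y\in B$ such that $\rho(X)$ has a solution $(1,y,\dots)$
for some $X$ which defines an element $x\in\cR G$. Such a $y$ reduces to $x$.
Combining systems shows that $S$ is a subring containing $\rho(KG)$. It maps onto
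$\cR G$: lift a solution $(1,x,\dots)$ and divide by its first coordinate.

Suppose that $X$ defines $0$, so $\pr_2=YX$ over $\cR G$, and let $\hat\xi$ solve
$\rho(X)$. By hypothesis, applied to $X$ with the row $\pr_2$ added, there is a
solution $\hat\xi'$ with the same reduction and with $\hat\xi_2'=0$. The column
$j=\hat\xi-\hat\xi'$ has entries in the $\cR G$-bimodule $J$ and satisfies
$Xj=0$. So $\hat\xi_2=j_2=YXj=0$. Thus $S\to\cR G$ is an isomorphism, and its
inverse extends $\rho$.
\end{proof}

If $N$ is normal in $G$, then $\cR N$ and $G$ generate a crossed product
$\cR N*G/N$ in $\cU G$. A lift which extends over $N$ extends to this crossed
product, since $\rho(gxg^{-1})=\rho(g)\rho(x)\rho(g)^{-1}$ for $x\in\cR N$ by
uniqueness.

\begin{lemma}\label{finite}
Let $N$ be normal of finite index $d$ in $G$ and satisfy $\At(m)$. Then $G$
satisfies $\At(md)$, $\cR G=\cR N*G/N$, and $G$ is rigid over $N$.
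\end{lemma}
\begin{proof}
Restriction to $N$ multiplies dimensions by $d$. The crossed product is
semisimple by Maschke's theorem, so it equals $\cR G$.
\end{proof}

\section{Stable subgroups}\label{sec:stable}

Let $G$ satisfy $\At(m)$, and let $W\subset l^2(G)^n$ be an \emph{arbitrary}
submodule. For $\mu\in[0,1]$ and rational $V\subset l^2(G)^n$ put
\[ f_\mu(V)=\dim(V\cap W)-\mu\dim V. \]
Additivity of the dimension gives
$f_\mu(V+V')+f_\mu(V\cap V')\ge f_\mu(V)+f_\mu(V')$.

\begin{lemma}\label{flag}
\begin{enumerate}
\item The function $f_\mu$ attains its supremum and has a largest maximizer
$W_\mu$. The rational submodules $W_\mu$ decrease with $\mu$.
\item $(W\oplus W')_\mu=W_\mu\oplus W'_\mu$.
\item We have $\dim W=\int_0^1\dim W_\mu\,d\mu$, and for every rational $V$
\[ \dim(V\cap W)\le\int_0^1\dim(V\cap W_\mu)\,d\mu. \]
\end{enumerate}
\end{lemma}
\begin{proof}
1. Let $s=\sup f_\mu$. Only finitely many dimensions of rational submodules
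occur. Let $d$ be the largest one for which the supremum in dimension $d$ is
$s$, and choose $\varepsilon>0$ with $f_\mu\le s-2\varepsilon$ in larger
dimensions. If $\dim V=d$ and $f_\mu(V),f_\mu(V')>s-\varepsilon$, then
$f_\mu(V+V')>s-2\varepsilon$, and so $V'\subset V$. Hence there is exactly one
such $V$. It satisfies $f_\mu(V)=s$ and contains every maximizer.

If $\nu\ge\mu$ and $V'$ is rational, then
\[ f_\mu(W_\mu+V')-f_\mu(W_\mu)\ge f_\mu(V')-f_\mu(V'\cap W_\mu)
   \ge f_\nu(V')-f_\nu(V'\cap W_\mu). \]
So $V'\subset W_\mu$ whenever the last difference is non-negative. This applies
to $V'=W_\nu$.

2. Given $V$, let $V_1$ be its intersection with the first summand of the
ambient module and $V_2$ its projection to the second. Then
$\dim V=\dim V_1+\dim V_2$ and
$\dim(V\cap(W\oplus W'))\le\dim(V_1\cap W)+\dim(V_2\cap W')$. Hence
$W_\mu\oplus W'_\mu$ is a maximizer, and no maximizer has larger dimension.

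3. The argument of 1 gives a largest maximizer $V(\mu)$ among the rational
submodules of $V$, and the displayed inequality gives $V(\mu)\subset V\cap W_\mu$.
The function $h(\mu)=f_\mu(V(\mu))$ is a maximum of finitely many affine
functions, and $h'(\mu)=-\dim V(\mu)$ where it is differentiable. Since
$h(0)=\dim(V\cap W)$ and $h(1)=0$, we obtain
$\dim(V\cap W)=\int_0^1\dim V(\mu)\,d\mu$. Both claims follow.
\end{proof}

\begin{definition}
A subgroup $H\le G$ is \emph{stable} in $G$ if $(W^G)_\mu=(W_\mu)^G$ for all $n$,
all submodules $W\subset l^2(H)^n$ and all $0<\mu<1$.
\end{definition}

Clearly $G$ is stable in itself. If $W$ is rational, then $W_\mu=W$ for
$0<\mu<1$. So for $K=\C$ every finite subgroup is stable. In general, stability
can be read off from one larger group.

\begin{proposition}\label{descent}
Let $H\le G$ and $\tilde G=G*_H(H\times F)$, where $F$ is free on
$t_1,t_2,\dots$. If $\tilde G$ satisfies $\At(m)$ for some $m$ and is rigid over
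$G$, then $H$ is stable in $G$.
\end{proposition}
\begin{proof}
Let $W\subset l^2(H)^n$, and let $q$ be the projection onto
$L=(W^{\tilde G})_\mu$. Left multiplication by $t_i$ preserves $W^{\tilde G}$,
rationality and dimensions. Hence it preserves $L$ and commutes with $q$.

As $L$ is rational, the entries of $q$ lie in $\cR G_k$ for some
$G_k=\langle G,t_1,\dots,t_k\rangle$. Put $t=t_{k+1}$ and
\[ J=\cR\tilde G\otimes_{\cR H}\cR\tilde G,\qquad B=\cR\tilde G\oplus J,
   \qquad J^2=0. \]
The element $u=1\otimes1$ commutes with $KH$. So there is a lift $\rho$ with
$\rho(t)=t(1+u)$ which is the inclusion on $KG$ and on the other $t_i$. It
extends over $G$, hence over $\tilde G$. By uniqueness, the extension is the
inclusion on $\cR G_k$.

An entry $x$ of $q$ therefore commutes in $B$ with both $t$ and $t(1+u)$. Thus
$x\otimes1=1\otimes x$. Since $\cR H$ is semisimple, there is a left
$\cR H$-linear retraction $r\colon\cR\tilde G\to\cR H$. Applying
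$a\otimes b\mapsto a\,r(b)$ gives $x=r(x)\in\cR H$.

So $L=L_0^{\tilde G}$ for a rational $L_0\subset l^2(H)^n$. Induction preserves
rationality and $f_\mu$. Consequently $L_0=W_\mu$ and $L_0^G=(W^G)_\mu$.
\end{proof}

\section{The Atiyah conjecture for groups acting on trees}\label{sec:tree}

\begin{theorem}\label{comb}
Let $G$ act on a tree $T$. Suppose that all vertex stabilizers satisfy $\At(m)$,
and that $G_e$ is stable in $G_v$ whenever $e$ is an edge at $v$.
\begin{enumerate}
\item $K_0(\cR G)$ is generated by the images of the $K_0(\cR G_v)$. In
particular, $G$ satisfies $\At(m)$.
\item A lift which extends over every $G_v$ extends over $G$.
\end{enumerate}
\end{theorem}
\begin{proof}
Fix an invariant orientation of $T$ and representatives of the orbits of vertices
and edges. From now on $v$ and $e$ run through these representatives. We choose
them so that the origin $o(e)$ of $e$ is a representative. The terminus of $e$ is
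then $g_e\tau(e)$, with $g_e\in G$ and $\tau(e)$ a representative.

\medskip\noindent
\emph{Step 1: local equations.} Consider systems with unknowns
$\xi_v\in l^2(G)^{n_v}$ and equations
\begin{equation}\label{system}
 X_v\xi_v=0,\qquad
 (\partial\xi)_e:=\alpha_e\xi_{o(e)}-g_e\beta_e\xi_{\tau(e)}=0 .
\end{equation}
Here $X_v$ is a matrix over $KG_v$, the matrices $\alpha_e,\beta_e$ have $n_e$
rows and entries in $K$, and almost all $n_v,n_e$ are zero.

We claim that any system $Xy=0$ over $KG$ can be put in this form by repeatedly
adding a new unknown $y''$ together with an equation $y''=gy'$, where $y'$ is an
old unknown and $g\in G$. Place $y$ at some vertex $v_0$. Call $(v,g)$
\emph{reachable} if we can produce an unknown at $v$ which is forced to equal
$gy$. A vertex equation leads from $(v,g)$ to $(v,hg)$ for $h\in G_v$. An edge
equation leads from $(\tau(e),g)$ to $(o(e),g_eg)$, or back. So reachability
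depends only on the vertex $g^{-1}v$ of $T$, and it passes to adjacent vertices.
Since $T$ is connected, every pair is reachable. Writing $X=\sum X_gg$ with
scalar matrices $X_g$, we can now impose $\sum X_g(gy)=0$ at $v_0$.

This procedure identifies the old and new solutions in any module over $KG$. It
therefore suffices to study the module $Z$ of solutions of \eqref{system}.

\medskip\noindent
\emph{Step 2: a maximum formula.} Let $W=(W_e)$ be a family of arbitrary
submodules $W_e\subset l^2(G_e)^{n_e}$. Let $V_v(W)$ consist of those
$\xi\in l^2(G_v)^{n_v}$ which satisfy $X_v\xi=0$ and
\[ \alpha_e\xi\in W_e^{G_v}\ \text{ if }o(e)=v,\qquad
   \beta_e\xi\in(g_e^{-1}W_eg_e)^{G_v}\ \text{ if }\tau(e)=v. \]
Then $\partial$ restricts to a map
$\partial_W\colon\bigoplus_vV_v(W)^G\to\bigoplus_eW_e^G$ with kernel in $Z$. Hence
\[ \chi(W):=\sum_v\dim V_v(W)-\sum_e\dim W_e\le\dim Z. \]
Equality holds if and only if $\ker\partial_W=Z$ and $\partial_W$ has dense image.

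We show that equality holds when $W_e$ is the closure of the set of restrictions
$(\alpha_e\xi_{o(e)})|_{G_e}$ with $\xi\in Z$. Since $Z$ is invariant under right
translation, every $\xi\in Z$ satisfies
$\alpha_e\xi_{o(e)}=g_e\beta_e\xi_{\tau(e)}\in W_e^G$. So $\ker\partial_W=Z$.

Fix an edge $e_0$, and let $T^+$ be the component of $T\setminus e_0$ containing
$o(e_0)$. For $\xi\in Z$ define
\[ \xi_v^+(g)=\xi_v(g)\ \text{ if }g^{-1}v\in T^+,\qquad
   \xi_v^+(g)=0\ \text{ otherwise}. \]
This cuts $\xi_v$ down to a union of cosets $G_vg$, so $\xi_v^+\in V_v(W)^G$.
Moreover, $(\partial\xi^+)_e(g)=0$ unless exactly one endpoint of the edge
$g^{-1}e$ lies in $T^+$. That happens only for $e=e_0$ and $g\in G_{e_0}$, and
then the value is $(\alpha_{e_0}\xi_{o(e_0)})(g)$. The closed image of
$\partial_W$ thus contains $W_{e_0}$, and hence $W_{e_0}^G$. This proves
$\chi(W)=\dim Z$.

\medskip\noindent
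\emph{Step 3: a rational maximizer.} Keep this $W$, and put
$W_\mu=((W_e)_\mu)_e$. For each $v$ let $\Gamma_v$ be the rational module of all
tuples $(\xi,(\alpha_e\xi)_{o(e)=v},(\beta_e\xi)_{\tau(e)=v})$ with $X_v\xi=0$.
Then $V_v(W)$ is isomorphic to the intersection of $\Gamma_v$ with
\[ l^2(G_v)^{n_v}\oplus\bigoplus_{o(e)=v}W_e^{G_v}
   \oplus\bigoplus_{\tau(e)=v}(g_e^{-1}W_eg_e)^{G_v}. \]
By stability and Lemma \ref{flag}(2), the flag of this direct sum is obtained by
replacing each $W_e$ with $(W_e)_\mu$. Lemma \ref{flag}(3) gives
\[ \dim V_v(W)\le\int_0^1\dim V_v(W_\mu)\,d\mu,\qquad
   \dim W_e=\int_0^1\dim(W_e)_\mu\,d\mu. \]
Therefore $\dim Z=\chi(W)\le\int_0^1\chi(W_\mu)\,d\mu$. As the integrand is at
most $\dim Z$, some $L=W_\mu$ satisfies $\chi(L)=\dim Z$.

Let $q_v$ and $q_e$ be the projections onto $V_v(L)$ and $L_e$. They are matrices
over $\cR G_v$ and $\cR G_e$. By Step 2, the map
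\begin{equation}\label{onto}
 \partial\colon\bigoplus_vq_v(\cR G)^{n_v}\longrightarrow
 \bigoplus_eq_e(\cR G)^{n_e}
\end{equation}
becomes surjective over $\cU G$, with kernel $Z$. By regularity it is split
surjective, and its kernel consists of all solutions of \eqref{system} over
$\cR G$. Thus $[Z]=\sum[q_v]-\sum[q_e]$, and assertion 1 follows from Lemma
\ref{basic}(\ref{kzero}).

\medskip\noindent
\emph{Step 4: lifts.} Let $\rho$ extend over all vertex groups. By uniqueness,
the extensions agree on the rings $\cR G_e$ and are compatible with conjugation
by the $g_e$. Hence $\rho(X_v)\rho(q_v)=0$, and $\rho(\partial)$ maps
$\bigoplus\rho(q_v)B^{n_v}$ into $\bigoplus\rho(q_e)B^{n_e}$.

Lift a solution over $\cR G$ to some $\hat\xi\in\bigoplus\rho(q_v)B^{n_v}$. Then
$\rho(\partial)\hat\xi\in\bigoplus q_eJ^{n_e}$. Since \eqref{onto} splits, we can
correct $\hat\xi$ by an element of $\bigoplus q_vJ^{n_v}$ so that
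$\rho(\partial)\hat\xi=0$. Now apply Lemma \ref{crit}.
\end{proof}

\section{Extensions with locally indicable or virtually abelian quotient}
\label{sec:ext}

\begin{proposition}\label{LI}
Let $N$ be a normal subgroup of $G$ which satisfies $\At(m)$, and let $G/N$ be
locally indicable. Then $K_0(\cR N)\to K_0(\cR G)$ is onto, and $G$ is rigid
over $N$.
\end{proposition}

The Atiyah conjecture for locally indicable groups is due to Jaikin-Zapirain and
L\'opez-\'Alvarez \cite{JL}. We need rigidity as well, so we give a proof which
yields both. The induction on complexity goes back to Hughes \cite{Hu} and to
Dicks, Herbera and S\'anchez \cite{DHS}.

Say that a non-zero ring $B$ has \emph{property} (P) if the following holds: if
$M$ is a square matrix with $1-M$ invertible, $b$ is a column, $c$ is a row, and
$cM^ib=0$ for all $i\ge0$, then $c(1-M)^{-1}b=0$.

\begin{lemma}\label{P}
Property {\rm(P)} holds for $e(\cU G)e$, where $e\in\cN G$ is a non-zero
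projection. It also holds for any ring $B$ with an ideal $J$ such that $J^2=0$
and $B/J$ is a skew field.
\end{lemma}
\begin{proof}
In the first case let $q$ be the supremum of the range projections of the columns
$M^ib$. Then $cq=0$ and $(1-q)Mq=0$. The injective operator $1-M$ maps the range
of $q$ into itself, hence onto itself by dimension. So $(1-M)^{-1}b$ lies in this
range.

In the second case let $S$ be the right span of the $M^ib$ and $S'$ the left span
of the $cM^i$. Then $S'S=0$. Modulo $J$, the matrix $1-M$ acts bijectively on
both spans. Therefore
\[ (1-M)^{-1}b=s+j,\qquad c(1-M)^{-1}=s'+j', \]
with $s\in S$, $s'\in S'$, and $j,j'$ over $J$. The column $(1-M)j=b-(1-M)s$ lies
in $S$ and has entries in $J$. Hence $c(1-M)^{-1}b=cj=(s'+j')(1-M)j=0$.
\end{proof}

Let $C*Q$ be a crossed product of a skew field $C$ with a group $Q$, and let
$\Gamma$ be its group of non-zero homogeneous elements. Fix a homomorphism from
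$C*Q$ to a ring $B$, which we omit from the notation. For $S\le Q$ let $B(S)$ be
the division closure of the image of $C*S$ in $B$.

\begin{lemma}\label{hughes}
Suppose that $Q$ is locally indicable and that $B$ has property {\rm(P)}. Suppose
also that $1-M$ is invertible whenever $S\le Q$ is finitely generated,
$\phi\colon S\to\Z$ is onto, $t\in\Gamma$ lies over an element of $\phi^{-1}(1)$,
and $M$ is a square matrix over $B(\ker\phi)t$. Then $B(Q)$ is a skew field.
\end{lemma}
\begin{proof}
\emph{Step 1: series.} Given $S,\phi,t$, put $B_n=B(\ker\phi)t^n$, and let $z$ be
a central variable. Let $\Theta_+\subset B[[z]]$ be the set of series
$f=c(1-zM)^{-1}b$ with $b,c$ over $B_0$ and $M$ over $B_1$. Put
$\ev(f)=c(1-M)^{-1}b$. Sums are represented by block diagonal matrices, and
products by
\[ c=(c_1,0),\qquad M=\begin{pmatrix}M_1&b_1c_2M_2\\0&M_2\end{pmatrix},\qquad
   b=\begin{pmatrix}b_1c_2b_2\\b_2\end{pmatrix}. \]
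These identities also hold at $z=1$. So $\Theta_+$ is a ring, and by (P) the map
$\ev$ is a well-defined ring homomorphism. The element $zt\in\Theta_+$ normalizes
$\Theta_+$. Hence $\ev$ extends to the ring $\Theta=\bigcup_k(zt)^{-k}\Theta_+$.

If the lowest non-zero coefficient of $f\in\Theta$ is invertible in $B$, then $f$
is invertible in $\Theta$. Indeed, $f-f(0)=zcM(1-zM)^{-1}b\in zt\Theta_+$ for
$f\in\Theta_+$, so that $\Theta\cap B[[z]]=\Theta_+$. After multiplying by a unit
we may thus assume $f\in\Theta_+$ and $f(0)=1$. Then
$f^{-1}=1-zcM(1-z(M-bcM))^{-1}b$.

\medskip\noindent
\emph{Step 2: expressions.} We define expressions and their values in $B$
recursively. An \emph{expression} is a finite, possibly empty, formal sum of
terms. A \emph{term} is a formal product $\gamma_1^{-1}\cdots\gamma_r^{-1}u$,
where $r\ge0$, $u\in\Gamma$, and the \emph{denominators} $\gamma_i$ are
expressions with invertible value. Expressions are multiplied distributively,
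moving elements of $\Gamma$ to the right by conjugation. Their values are exactly
the elements of $B(Q)$.

Using the natural (Hessenberg) sum $\oplus$ and product $\otimes$ of ordinals,
define the \emph{complexity} by
\[ \Bigl|\sum_i\sigma_i\Bigr|=\bigoplus_i|\sigma_i|,\qquad
   |\gamma_1^{-1}\cdots\gamma_r^{-1}u|=\bigotimes_i\omega^{\omega^{|\gamma_i|}}. \]
Then $|\alpha\beta|=|\alpha|\otimes|\beta|$, and the complexity of a term is a
power of $\omega$. Recall that the ordinals below $\omega^a$ are closed under
$\oplus$, and those below $\omega^{\omega^a}$ are closed under $\oplus$ and
$\otimes$.

Call a non-empty expression \emph{normalized} if the unit $u$ of its first term
lies in $C$ and all its denominators are normalized. By factoring out units from
the inside, every non-empty expression can be rewritten as a normalized one of
the same complexity, times an element of $\Gamma$.

\medskip\noindent
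\emph{Step 3: induction.} We prove by induction on $|\alpha|$ that the value of
$\alpha$ is zero or invertible. We may assume that $\alpha$ is normalized. Let
$S\le Q$ be generated by the images of all units occurring in $\alpha$, at any
depth. If $S=1$, the value lies in the image of $C$. Otherwise choose
$\phi\colon S\to\Z$ onto, and form $\Theta$. Call an expression \emph{pure} if
$\phi$ vanishes on all units occurring in it. Then $\alpha$ is not pure.

Let $\beta$ be $\alpha$ or a denominator occurring in it. We construct
$f_\beta\in\Theta$ such that $\ev(f_\beta)$ is the value of $\beta$. If $\beta$
is pure, $f_\beta$ will be constant. If not, each coefficient of $f_\beta$ will
be the value of an expression of complexity less than $|\beta|$. Suppose that
this has been done for the denominators of $\beta$.

Let $\gamma$ be a denominator of $\beta$ which is not pure. The coefficients of
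$f_\gamma$ have complexity less than $|\gamma|\le|\alpha|$, so each is zero or
invertible. Also $f_\gamma\ne0$, since $\ev(f_\gamma)$ is invertible. By Step 1,
$f_\gamma^{-1}\in\Theta$. Its coefficients are finite signed sums of products of
coefficients of $f_\gamma$ and of the inverse of the lowest one. They therefore
have complexity less than $\omega^{\omega^{|\gamma|}}$. For a pure denominator
$\gamma$, the series $f_\gamma^{-1}$ is constant, of complexity
$\omega^{\omega^{|\gamma|}}$.

To a term $\sigma=\gamma_1^{-1}\cdots\gamma_r^{-1}u$ of $\beta$ assign the series
$f_{\gamma_1}^{-1}\cdots f_{\gamma_r}^{-1}uz^{\phi(u)}$, and let $f_\beta$ be the
sum of these series. If some $\gamma_i$ is not pure, each coefficient of the
series of $\sigma$ is a finite sum of products of complexity less than
$|\sigma|$. It then has complexity less than $|\sigma|$ itself. If all $\gamma_i$
are pure, the series has a single coefficient, of complexity $|\sigma|$, in
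degree $\phi(u)$.

Now suppose that $\beta$ is not pure. If it has a denominator which is not pure,
the strict bound follows. Otherwise its first term has degree $0$ and another
term has non-zero degree. Then each coefficient of $f_\beta$ omits a term, and
the strict bound follows again.

In particular, each coefficient of $f_\alpha$ is zero or invertible. So
$f_\alpha$ is zero or a unit of $\Theta$, and $\ev(f_\alpha)$ is zero or
invertible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{LI}]
Put $D=\cR N$ and $R=D*G/N$. The group $G/N$ permutes the simple factors of the
semisimple ring $D$. From each orbit choose one factor and a minimal projection
$e$ in it, and let $Q_e$ be the stabilizer of this factor. The space $eDge$ is
zero unless $gN\in Q_e$, in which case it is spanned over the skew field $eDe$ by
a unit of $eRe$. So $eRe=eDe*Q_e$.

The central idempotents of $D$ belonging to one orbit add up to a central
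idempotent of $\cU G$. The minimal idempotents of $D$ below it are equivalent in
$R$ to the corresponding $e$. Hence there are matrix units in $R$ which give
\[ R=\prod_eM_{k_e}(eRe)\ \subset\ \cU G=\prod_eM_{k_e}(e(\cU G)e). \]

We apply Lemma \ref{hughes} to $eRe\to e(\cU G)e$. Given $S,\phi,t,M$, let $G_S$
be the preimage of $S$ in $G$. For $|\zeta|=1$, the rule
$g\mapsto\zeta^{\phi(g)}g$ defines a dimension-preserving automorphism of
$\cU G_S$. It fixes $e$ and sends $M$ to $\zeta M$. So the modules
$\ker(1-\zeta M)$ all have the same dimension. They are independent, being
eigenspaces of $M$, and hence they are zero. Thus $1-M$ is invertible.

It follows that the division closure $\Delta_e$ of $eRe$ is a skew field. It lies
in the regular ring $e(\cR G)e$. As $\prod_eM_{k_e}(\Delta_e)$ is regular and
contains $KG$, we get
\begin{equation}\label{wedd}
 \cR G=\prod_eM_{k_e}(\Delta_e).
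\end{equation}
So the classes of the projections $e\in\cR N$ generate $K_0(\cR G)$.

Let $\rho\colon KG\to B$ be a lift which extends over $N$, and hence to $R$. The
ring $\rho(e)B\rho(e)$ has a square-zero ideal with quotient $\Delta_e$. It has
property (P), and the matrices $1-M$ are invertible over it because their
reductions are. By Lemma \ref{hughes}, the division closure of $\rho(eRe)$ in it
is a skew field. This skew field reduces isomorphically onto $\Delta_e$. The
inverse isomorphisms, together with the images of the matrix units, extend $\rho$
to $\cR G$.
\end{proof}

The $K_0$ statement in the next proposition follows Linnell \cite{Li}.

\begin{proposition}\label{VA}
Let $N$ be a normal subgroup of $G$ which satisfies $\At(m)$, and let $G/N$ be
finitely generated and virtually abelian. Then $G$ is rigid over $N$, and
$K_0(\cR G)$ is generated by the images of $K_0(\cR G_E)$, where $G_E$ runs
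through the preimages of the finite subgroups $E\le G/N$.
\end{proposition}
\begin{proof}
Choose a normal subgroup $G'\supset N$ of finite index with $G'/N$ free abelian.
Rigidity follows from Proposition \ref{LI} and Lemma \ref{finite}, which also
show that $\cR G$ is semisimple.

Put $D=\cR N$, $R'=D*G'/N$ and $R=D*G/N$. The corners $eR'e$ in the preceding
proof are Noetherian domains, so the $\Delta_e$ are their Ore localizations. By
\eqref{wedd}, $\cR G'$ is flat over $R'$. Therefore
$\cR G=R\otimes_{R'}\cR G'$ is flat over $R$, and we obtain a map
$G_0(R)\to K_0(\cR G)$. Its image contains the cokernels of all matrices over
$KG$, so it is onto by Lemma \ref{basic}(\ref{kzero}).

Moody's theorem \cite{Mo} says that, for a crossed product of a Noetherian ring
$D$ with a polycyclic-by-finite group, $G_0$ is generated by modules induced from
the rings $D*E$ with $E$ finite. Here $D*E=\cR G_E$ is semisimple by Lemma
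\ref{finite}, and the claim follows.
\end{proof}

\section{Proofs of the Atiyah conjecture}\label{sec:proofs}

\begin{definition}
A homomorphism $p\colon G\to Q$ is an \emph{$m$-map} if $p^{-1}(E)$ satisfies
$\At(m)$ for all finite $E\le Q$. A group $Q$ is \emph{admissible} if, for every
$m$ and every $m$-map $p\colon G\to Q$,
\begin{enumerate}
\item $K_0(\cR G)$ is generated by the images of the $K_0(\cR p^{-1}(E))$, so
that $G$ satisfies $\At(m)$; and
\item $G$ is rigid over $\ker p$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{adm}
The class of admissible groups has properties 1--3 of Definition \ref{defE}, and
it is closed under subgroups.
\end{lemma}
\begin{proof}
Locally indicable groups and finitely generated virtually abelian groups are
admissible by Propositions \ref{LI} and \ref{VA}. In particular, finite groups
are admissible.

Let $q\colon Q\to P$ be a homomorphism such that $P$ and all preimages of finite
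subgroups are admissible. Let $p\colon G\to Q$ be an $m$-map. For finite $E\le P$,
the restriction $(qp)^{-1}(E)\to q^{-1}(E)$ is an $m$-map. So $(qp)^{-1}(E)$
satisfies $\At(m)$, is rigid over $\ker p$, and has its $K_0$ generated as
required. Thus $qp$ is an $m$-map. Admissibility of $P$ and transitivity show that
$Q$ is admissible. Taking $q$ injective gives closure under subgroups.

If $G$ is the directed union of subgroups $G_i$, then $\cR G=\bigcup\cR G_i$, and
extensions of a lift over the $G_i$ are compatible by uniqueness. This gives
closure under directed unions.

Finally, the elementary amenable groups are exhausted by classes
$\mathcal A_\alpha$ as follows \cite[Section 3]{KLM}, \cite[Section 3]{Sc}. The
class $\mathcal A_0$ consists of the finite groups, and unions are taken at limit
ordinals. A group in $\mathcal A_{\alpha+1}$ has a normal subgroup which is
locally in $\mathcal A_\alpha$, with finitely generated virtually abelian
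quotient. Being locally in $\mathcal A_\alpha$ passes to finite extensions. So
all these groups are admissible by induction.
\end{proof}

\begin{proposition}\label{stable}
Let $p\colon G\to Q$ be an $m$-map, where $Q$ has an admissible subgroup of
finite index. Then $H=p^{-1}(P)$ is stable in $G$ for every subgroup $P\le Q$.
\end{proposition}
\begin{proof}
Let $N=\ker p$ and $\tilde G=G*_H(H\times F)$. Extend $p$ to
$\tilde p\colon\tilde G\to Q$ by sending $F$ to $1$. The group $\tilde G$ is a
multiple HNN extension of $G$. It acts on a tree with vertex stabilizers conjugate
to $G$ and edge stabilizers conjugate to $H$. The subgroup $N\le H$ is normal in
$\tilde G$, so it acts trivially.

For finite $E\le Q$, the vertex stabilizers of $\tilde p^{-1}(E)$ are conjugates
of groups $p^{-1}(E')$ with $E'$ conjugate to $E$. They satisfy $\At(m)$ and
contain $N$ with finite index. For $E=1$ all vertex and edge stabilizers equal
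$N$. By Theorem \ref{comb}, $\ker\tilde p$ satisfies $\At(m)$ and is rigid over
$N$.

Suppose first that $Q$ is finite. Then Lemma \ref{finite} shows that $\tilde G$
satisfies $\At(m|Q|)$ and is rigid over $N$. So $H$ is stable by Proposition
\ref{descent}. This case shows that, in any group satisfying $\At(m)$, every
subgroup of finite index is stable.

In general we can therefore apply Theorem \ref{comb} to each $\tilde p^{-1}(E)$.
It shows that $\tilde p$ is an $m$-map. Let $Q'$ be an admissible normal subgroup
of finite index in $Q$. Then $\tilde p^{-1}(Q')$ satisfies $\At(m)$ and is rigid
over $\ker\tilde p$, hence over $N$. Lemma \ref{finite} and Proposition
\ref{descent} complete the proof as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
We show that every group in $\cE$ is admissible. By Lemma \ref{adm}, it remains to
consider a group $Q$ which acts on a tree with admissible vertex stabilizers.

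Let $p\colon G\to Q$ be an $m$-map, and let $G$ act on the tree through $p$. The
groups $G_v=p^{-1}(Q_v)$ satisfy $\At(m)$ and are rigid over $\ker p$, and their
$K_0$ is generated as required. Proposition \ref{stable}, applied to
$G_v\to Q_v$, shows that $G_e=p^{-1}(Q_e)$ is stable in $G_v$ for each edge $e$ at
$v$. The two assertions of Theorem \ref{comb} now say that $Q$ is admissible.

For the corollary take $p$ to be the identity, and note that a finite group $E$
satisfies $\At(|E|)$ and has $\cR E=KE$. If $G$ is torsion-free, the regular ring
$\cR G$ has no idempotents other than $0$ and $1$, so it is a skew field.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trees}]
In the first case $G_v\to G_v/N$ is an $m$-map, and $G_e$ is stable by
Proposition \ref{stable}. The second case was noted in Section \ref{sec:stable}.
Now apply Theorem \ref{comb}. For virtually locally indicable vertex groups take
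$N=1$. For a locally finite tree take $N$ to be the normal core of $G_e$ in $G_v$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{class}]
Subgroups and extensions with torsion-free quotient are covered by property
\ref{ext} of Definition \ref{defE}, and free products by property \ref{tre}. For
$G,H\in\cE$ and finite $E\le H$, projection to $G$ shows that $G\times E\in\cE$.
Projection to $H$ then shows that $G\times H\in\cE$, and property \ref{uni} gives
arbitrary direct sums. The statement on products of trees follows by induction on
the number of factors.

Virtually free groups act on trees with finite stabilizers \cite[IV.1.6]{DD}.
The class $\mathcal C$ is built from them in the same way as the classes
$\mathcal A_\alpha$ are built from finite groups \cite[Lemma 4.9]{Li}. The
induction in Lemma \ref{adm} therefore gives $\mathcal C\subset\cE$.
\end{proof}

\section{Generalizations}\label{sec:gen}

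One would like to know that $\At(m)$ passes from the vertex groups to any graph of
groups, without further hypotheses. We do not prove this. Steps 1 and 2 of the
proof of Theorem \ref{comb} hold for every action on a tree, so the only missing
ingredient is stability. For the conclusions of Theorem \ref{comb}, which include
the lifting statement, stability is the exact condition.

\begin{proposition}
Let $G$ satisfy $\At(m)$, and let $H\le G$. Then $H$ is stable in $G$ if and only
if $G*_H(H\times F)$ satisfies $\At(m)$ and is rigid over $G$.
\end{proposition}
\begin{proof}
One direction is Proposition \ref{descent}. For the other, apply Theorem
\ref{comb} to the tree of the HNN extension, noting that a lift which extends
over $G$ extends over its conjugates.
\end{proof}

We know no unstable subgroup of a group satisfying $\At(m)$. We also do not know
whether admissibility passes to arbitrary finite extensions, or to the direct and
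inverse limits used to define $\mathcal D$. For this reason the groups of
$\mathcal D$ enter Theorem \ref{main} as preimages, and we do not claim that they
all lie in $\cE$.

\end{document}
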